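\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\title[Hilbert transforms along sparse sequences]
{Endpoint estimates for discrete Hilbert transforms\\ along sparse sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the discrete Hilbert transforms along $n^3$, $(n,n^2)$,
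$\lfloor n^c\rfloor$ and the primes are not of weak type $(1,1)$, and that the
corresponding ergodic series diverge on $L_1$. For random sequences we find the
exact endpoint class. At density $n^{-\alpha}$, $0<\alpha<1/2$, it is
$L\log\log\log L$, and at positive density it is $L_1$. The upper bound covers
maximal truncations and rests on the linearization by ordered products
introduced by Cao and Li.
\end{abstract}
\maketitle

\section{Introduction}

Given points $a_n\in\Z^d$ and weights $w_n$, define, for finitely supported $f$,
\[
Hf(x)=K*f(x)=\sum_{n\ne0}\frac{w_n}{n}f(x-a_n).
\]
Let $H_Nf$ be the sum over $|n|\le N$, and put $H^*f=\sup_N|H_Nf|$. For a
measure preserving action $T$ of $\Z^d$, the same symbols denote the sums with
$f\circ T^{-a_n}$ in place of $f(\cdot-a_n)$. If $a_n=n$ and $w_n=1$, then $H^*$
is of weak type $(1,1)$, and Cotlar \cite{Cotlar} proved that the ergodic series
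converges almost everywhere for $f\in L_1$.

For sparse sequences the range $1<p<\infty$ is well understood. Polynomial
sequences were treated on $\ell_2$ by Arkhipov and Oskolkov \cite{AO} and by
Stein and Wainger \cite{SW}, and on $\ell_p$ by Ionescu and Wainger \cite{IW}.
Almost everywhere convergence is due to Mirek, Stein and Trojan \cite{MST}, and
for the primes to Mirek and Trojan \cite{MT}. Lacey and Spencer \cite{LS} proved
sparse bounds for random sequences.

At $p=1$ much is known about the associated \emph{averages}. Their maximal
function fails to be of weak type $(1,1)$ along the squares \cite{BM}, and along
higher powers and the primes \cite{LaV2}. It is of weak type $(1,1)$ along
$\lfloor n^c\rfloor$ for $c$ close to $1$, by Urban and Zienkiewicz \cite{UZ},
and along random sequences of density $n^{-\alpha}$, $\alpha<1/2$, by LaVictoire
\cite{LaV1}; see \cite{CLZ} for a noncommutative version. None of these results
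decides the endpoint for $H$. The closest work is that of Paluszy\'nski and
Zienkiewicz \cite{PZ}. For $\lfloor n^c\rfloor$ with $c$ close to $1$, they
obtain weak type $(1,1)$ bounds, uniform in $N$, for the part
$N^\theta\le|n|\le N$ of the transform and for its maximal truncations. As far
as we know, the question for the whole transform has remained open in each of
these cases. We answer it in the negative, and for random sequences we
determine what holds instead.

Consider the following transforms.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $w_n=1$ and $a_n=P(n)$, where $P:\Z\to\Z^d$ is a polynomial map with
integer coefficients, of degree at least $2$, with a component of odd degree.
\item $w_n=1$ and $a_{\pm n}=\pm\lfloor n^c\rfloor$ for $n\ge1$, where $c>1$.
\item $a_n=n$, with $w_n=\log|n|$ if $|n|$ is prime and $w_n=0$ otherwise.
\item $a_n=n$ and $w_n=\xi_n/\sigma_{|n|}$, where the $\xi_n\in\{0,1\}$,
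$n\ne0$, are independent and $\PP(\xi_n=1)=\sigma_{|n|}\in(0,1]$.
\end{enumerate}
Call a nondecreasing function $\varphi\ge0$ \emph{admissible} for $H$ if
\[
|\{|Hf|\ge1\}|\le\sum_x|f(x)|\,\varphi(|f(x)|)
\]
for all finitely supported $f$. Thus $H$ is of weak type $(1,1)$ exactly when
some constant is admissible.

\begin{theorem}\label{thm:fail}
None of the transforms \textup{(a)}, \textup{(b)}, \textup{(c)} is of weak type
$(1,1)$. In cases \textup{(a)} and \textup{(b)}, every admissible $\varphi$
satisfies $\varphi(t)\ge\frac18\log\log\log t-C$ for large $t$.
\end{theorem}

In case (d) we assume that, for some $0<\alpha<1$,
\begin{equation}\label{eq:sigma}
\sigma_n\text{ is nonincreasing and }n^\alpha\sigma_n\text{ is nondecreasing}.
\end{equation}
Fix $1<\kappa<1/\alpha$, and fix $t_1\ge3$ such that
$(\sigma_1t)^{1/\alpha}\ge t^\kappa$ for $t\ge t_1$. Set
\[
t_{l+1}=\inf\{n:\sigma_n\le1/t_l\},\qquad
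\Lambda(t)=\log\big(e+|\{l:t_l\le t\}|\big),
\]
where the sequence stops if it reaches $\infty$. Since
$\sigma_n\ge\sigma_1n^{-\alpha}$, we have $t_{l+1}\ge t_l^\kappa$. The function
$\Lambda$ is bounded if $\inf\sigma_n>0$. It is comparable to $\log\log\log t$
if $\sigma_n=n^{-\alpha}$. If $\sigma_n=1/\log(n+21)$, it is comparable to
$\log\log^*t$, where $\log^*$ is the iterated logarithm.

\begin{theorem}\label{thm:random}
Under \eqref{eq:sigma}, the transform \textup{(d)} almost surely has the
following properties, with a random constant $C$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $\alpha<1/2$, then for all finitely supported $f$ and $\lambda>0$,
\[
|\{H^*f>\lambda\}|\le
C\sum_x\frac{|f(x)|}{\lambda}\,\Lambda\Big(\frac{|f(x)|}{\lambda}\Big).
\]
\item Every admissible $\varphi$ satisfies $\varphi\ge\frac18\Lambda-C$. In
particular, $H$ is not of weak type $(1,1)$ if $\sigma_n\to0$.
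\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ergodic}
Consider measure preserving actions on standard probability spaces. The
exceptional sets of random sequences below do not depend on the action.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item In cases \textup{(a)--(c)}, and almost surely in case \textup{(d)} with
$\sigma_n\to0$, every free action admits $f\in L_1$ with $H^*f=\infty$ a.e.
\item In case \textup{(d)} with $\alpha<1/2$, almost surely $H_Nf$ converges
a.e.\ for every action and every $f$ with $\int|f|\Lambda(|f|)<\infty$.
\item For almost every choice of signs $\epsilon_n$, the series
$\sum_{n\ge1}\epsilon_nn^{-1}f\circ T^n$ converges a.e.\ for every invertible
$T$ and every $f\in L_1$.
\end{enumerate}
\end{corollary}

\begin{remark}
Along a random sequence of density $n^{-\alpha}$, $\alpha<1/2$, the averages
therefore converge on $L_1$ while the Hilbert transform does not. The series in
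(iii) goes back to Rosenblatt \cite{Ros}. Its convergence is known for
$f\in L_p$, $p>1$; see \cite{Cuny,Dem} and their references. We know of no
earlier proof for $p=1$. We prove no upper bounds in cases (a)--(c), or in case
(d) with $\alpha\ge1/2$. Our examples say nothing about the continuous Hilbert
transform along the parabola.
\end{remark}

The upper bound uses the linearization of Cao and Li \cite{CL}, devised
for noncommutative maximal rough singular integrals. They multiply the piece at
each scale by an ordered product $\prod_i(1-h_i+zh_i)$ of factors attached to
the coarser scales. On nested enlarged grids this product passes through the
convolution. Partial sums are then recovered from one full sum by integrating
in $z$, with a loss logarithmic in the overlap of the projections $h_i$. The
Rademacher--Menshov theorem alone would lose the logarithm of the number of
scales, which Theorem~\ref{thm:random}(i) cannot afford. In \cite{CL} the $h_i$
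are support projections, and for a sparse kernel these overlap too much. We let
$h_i$ mark instead the scales at which the accumulated local mass crosses a
multiple of a small threshold. Related stopping times appear in
\cite{KL,Lai,PZ}. The splitting by height and the $L_2$ estimate for full sums
follow \cite{Christ,UZ,LaV1}.

The lower bounds have a similar feature: for a sparse kernel, factors
attached to \emph{finer} scales pass through the convolution as well. One can
then pull out a single product over all scales, so that a full sum reproduces a
sum of absolute values. On a sumset these absolute values are independent, and
independent positive weak $L_1$ variables gain a logarithm when added. That gain
is classical \cite{StWe}, and independent copies are also superposed in
\cite{BM}.

Section~\ref{sec:pre} fixes the grids and records the properties of the random
kernels. Section~\ref{sec:main} derives both theorems from several lemmas.
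Section~\ref{sec:products} carries out the linearization,
Section~\ref{sec:blocks} constructs the counterexamples, and
Section~\ref{sec:aux} proves the two remaining lemmas.
Corollary~\ref{cor:ergodic} is proved in Appendix~\ref{sec:ergodic}. Constants
$C,c>0$ may depend on the kernel, but on nothing else unless indicated.

\section{Preliminaries}\label{sec:pre}

We use the supremum norm on $\Z^d$. We write $e(\theta)=e^{2\pi i\theta}$ and
$\widehat f(\theta)=\sum_nf(n)e(-n\theta)$, and $\|\theta\|$ is the distance
from $\theta$ to $\Z$. For an integer $h\ge1$, the Fej\'er polynomial
$\Phi_h(\theta)=h^{-2}|\sum_{0\le n<h}e(n\theta)|^2$ has degree less than $h$,
coefficients in $[0,1/h]$ and integral $1/h$. It satisfies $\Phi_h\ge c$ on
$\{\|\theta\|\le1/(2h)\}$.

\subsection{The dyadic martingales and enlarged grids}

For $j\ge0$, let $\Q_j$ be the partition of $\Z$ into dyadic intervals of length
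$2^j$, with conditional expectation $\E_j$. Put $\E_j=\mathrm{Id}$ for $j<0$,
and $\Delta_j=\E_j-\E_{j+1}$.

For $\gamma\in\Z/5\Z$, let $\Q_j^\gamma$ be the partition into the intervals
$[2^ju,2^j(u+5))$ with $2^ju\equiv\gamma\pmod5$. Every endpoint at level $j+1$
is an endpoint at level $j$, so these partitions are nested. For each
$I\in\Q_j$, the concentric enlargement $5I$ belongs to $\Q_j^\gamma$ for exactly
one $\gamma$. Suppose that $b$ is supported on those $I\in\Q_j$ with
$5I\in\Q_j^\gamma$, and that $\chi$ is supported in $\{|n|<2^{j+1}\}$. Then
$\chi*(\one_Ib)$ is supported in $5I$, and hence
\begin{equation}\label{eq:through}
w\cdot(\chi*b)=\chi*(wb)\qquad\text{for every $\Q_j^\gamma$-measurable }w.
\end{equation}
This is the scalar form of the grid construction in \cite[Section~5]{CL}.

\subsection{The random kernels}

In case (d), put $D_j=2^j\sigma_{2^j}$. By \eqref{eq:sigma}, $n\sigma_n$ is
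nondecreasing and $2^{1-\alpha}\le D_{j+1}/D_j\le2$. Set
\[
\psi(n)=\frac1n,\qquad
\nu^\pm(n)=\frac{\xi_n-\sigma_{|n|}}{|n|\sigma_{|n|}}\one_{\{\pm n>0\}}.
\]
For a kernel $\chi$, let $\chi_j$ be its restriction to $2^j\le|n|<2^{j+1}$. Then
\begin{equation}\label{eq:split}
K_j=\psi_j+\nu_j^+-\nu_j^-,\qquad |K_j|=|\psi_j|+\nu_j^++\nu_j^-,\qquad
|\nu_j^\pm|\le\nu_j^\pm+2|\psi_j|.
\end{equation}
From now on $\nu$ is either $\nu^+$ or $\nu^-$. For $j\le j'$, define
\[
\rho_{j,j'}(u)=\sum_n\nu_j(n)\nu_{j'}(n+u),
\]
except that we set $\rho_{j,j}(0)=0$. Put
\[
Z_{j,j'}=\sum_u\max_{|r|\le2^j}|\rho_{j,j'}(u+r)|.
\]

\begin{lemma}\label{lem:random}
Almost surely there is $C$ such that, for all $j\ge0$ and all intervals $I$,
\begin{gather}
|\operatorname{supp}K_j|\le CD_j,\qquad \|\nu_j\|_1\le C,\qquad
\|\nu_j\|_2^2\le C/D_j,\label{eq:size}\\
\|\widehat{\nu_j\one_I}\|_\infty\le CD_j^{-1/4}.\label{eq:fourier}
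\end{gather}
If $\alpha<1/2$ and $\delta=(1-2\alpha)/16$, then almost surely we also have
\begin{equation}\label{eq:corr}
Z_{j,j'}\le C2^{-\delta j}\qquad\text{whenever }j\le j'\text{ and }
\sigma_{2^{j'}}\ge\sigma_12^{-j/2}.
\end{equation}
\end{lemma}

Let $\alpha<1/2$. A \emph{window} is a set $\J$ of consecutive nonnegative
integers such that $\sigma_{2^{j'}}\ge\sigma_12^{-j/2}$ for all $j,j'\in\J$. The
set $\{j:t_l^2\le2^j<t_{l+1}\}$ is a window, because $\sigma_{2^{j'}}>1/t_l$ on
it. Any interval on which $j'\le j/(2\alpha)$ is a window, because
$\sigma_{2^{j'}}\ge\sigma_12^{-\alpha j'}$. Hence each set
$\{j:t_l\le2^j<t_{l+1}\}$ is a disjoint union of at most $C$ windows, and so is
$\{j:2^j<t_1\}$. We fix the resulting partition of $\{j\ge0\}$.

\section{Proof of the main theorems}\label{sec:main}

\subsection{The lower bounds}

Let $K$ be any function on $\Z^d$, and put $u=K/|K|$ on its support. For
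$M,L,R\ge1$, a finite set $S\subset\operatorname{supp}K\setminus\{0\}$ is an
\emph{$(M,L,R)$-block} if
\begin{enumerate}[label=\textup{(B\arabic*)},leftmargin=2.8em]
\item $\sum_{a\in S}|K(a)|\ge M$ and $\max_S|K|\le L\min_S|K|$;
\item $K(a+r)=0$ whenever $a\in S$ and $0<|r|\le2R$;
\item for all $|r|\le2R$,
\[
\frac1{|S|}\sum_{a\in S}\Big|\sum_{a'\in S\setminus\{a\}}u(a')K(a-a'+r)\Big|
\le(3R)^{-d-1}.
\]
\end{enumerate}

\begin{lemma}\label{lem:sumset}
Let $M\ge16$ and $k\ge16L$. Suppose that $S_i$ is an $(M,L,R_i)$-block for
$1\le i\le k$, and that $R_{i+1}\ge R_i+\max_{a\in S_i}|a|$ for $i<k$. Then there
is a finitely supported $F\ne0$ such that
\begin{equation}\label{eq:F}
|\{|K*F|\ge1\}|\ge\frac M8\|F\|_1,\qquad \|F\|_\infty\le\max_i|S_i|.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:blocks}
Let $M\ge16$ and $L=e^{M+2}$. The constants $A\ge1$ and $l_0\ge2$ below do not
depend on $M$.
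\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item In cases \textup{(a)} and \textup{(b)}, for every $R\ge L$ there is an
$(M,L,R)$-block in $[-R^A,R^A]^d$.
\item In case \textup{(c)}, there is an $(M,L,R)$-block for every $R$.
\item In case \textup{(d)} with $\sigma_n\to0$, almost surely there is an
$(M,L,R)$-block in $[1,t_l^2]$ whenever $l\ge l_0$ and
$L\le R\le t_{l-1}^{1/A}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fail} and Theorem~\ref{thm:random}(ii)]
Put $k=\lceil16L\rceil$, so that $\log k\le M+C$. If $F$ satisfies \eqref{eq:F}
and $\varphi$ is admissible, then
\begin{equation}\label{eq:phi}
\varphi(\|F\|_\infty)\ge M/8.
\end{equation}
In cases (a)--(c) we can choose the blocks one after another. So such an $F$
exists for every $M$, and no constant is admissible.

In cases (a) and (b), take $R_1=L$ and $R_{i+1}=R_i^{A+1}$. Then
$\|F\|_\infty\le(3R_{k+1})^d$, so $\|F\|_\infty\le\exp\exp\exp(M+C)$. Given a
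large $t$, apply \eqref{eq:phi} with $M=\log\log\log t-C$.

In case (d) we may assume $\sigma_n\to0$, since otherwise $\Lambda$ is bounded.
Fix an integer $p$ with $\kappa^{p-1}\ge3A$. Take $l_i=l_0+p(k+i)$ and
$R_i=t_{l_i-1}^{1/A}$. Then $R_1\ge L$ and
$R_{i+1}\ge t_{l_i}^3\ge R_i+t_{l_i}^2$. We obtain $F$ with
$\|F\|_\infty\le t_{l_k+p}$, so $\Lambda(\|F\|_\infty)\le M+C$. Given $t$ with
$\Lambda(t)$ large, choose $M=\Lambda(t)-C-1$. Then $\|F\|_\infty<t$, and
\eqref{eq:phi} applies.
\end{proof}

\subsection{Reduction to dyadic truncations}

We turn to Theorem~\ref{thm:random}(i), and fix a realization for which
Lemma~\ref{lem:random} holds. Since $\Lambda(2t)\le C\Lambda(t)$, it suffices to
prove, for finitely supported $f\ge0$, that
\begin{equation}\label{eq:goal}
|\{H^*f>C\}|\le C\sum_xf(x)\Lambda(f(x)).
\end{equation}
We start from
\begin{equation}\label{eq:dyadic}
H^*f\le\sup_J\Big|\sum_{j\le J}K_j*f\Big|+\sup_j|K_j|*f.
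\end{equation}
The kernels $\psi_j$ are handled by the following estimate.

\begin{lemma}\label{lem:smooth}
For a finite family of finitely supported functions $g_i\ge0$, $i\ge-1$,
\[
\Big\|\sup_J\Big|\sum_{j=0}^J\psi_j*\sum_{i<j}g_i\Big|\Big\|_2
\le C\Big\|\sum_ig_i\Big\|_2.
\]
\end{lemma}

Suppose first that $f\le1$. Then $|\psi_j|*f\le2$, and
$\sum_j\|\nu_j*f\|_2\le C\|f\|_2$ by \eqref{eq:fourier}. Together with
\eqref{eq:split} and Lemma~\ref{lem:smooth} for $g_{-1}=f$, this gives
\eqref{eq:goal} by Chebyshev's inequality. We may therefore assume that $f>1$ on
its support.

The support of $f$ is covered by the maximal dyadic intervals $Q$ on which the
average of $f$ exceeds $1$. These averages are at most $2$, and
$\sum|Q|\le\|f\|_1$. For $x\in\operatorname{supp}f$, let $2^{q(x)}$ be the length
of the interval $Q$ containing $x$. Define $m(x)\ge1$ by
$D_{m(x)-1}<f(x)\le D_{m(x)}$. Put
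\[
\ell=\max(m,q),\qquad f_j=f\one_{\{\ell<j\}},\qquad
\Omega=\bigcup_Q5Q\ \cup\bigcup_{x\in\operatorname{supp}f}\ \bigcup_{j\le m(x)}
(x+\operatorname{supp}K_j).
\]
By \eqref{eq:size} and $D_{m(x)}\le2f(x)$, we have $|\Omega|\le C\|f\|_1$.
Outside $\Omega$ we may replace $f$ by $f_j$ in the $j$th terms of
\eqref{eq:dyadic}. Moreover $\E_jf_j\le2$, so $|\psi_j|*f_j\le10$. Hence
\eqref{eq:split} gives, outside $\Omega$,
\begin{equation}\label{eq:V}
H^*f\le10+V(\psi)+3V(\nu^+)+3V(\nu^-),\qquad
V(\chi)=\sup_J\Big|\sum_{j\le J}\chi_j*f_j\Big|.
\end{equation}

\subsection{The smooth part}

Let $\mathsf E$ denote averaging over the intervals $Q$. The function
$\one_Q(f_j-\mathsf Ef_j)$ has mean zero and vanishes unless $|Q|<2^j$. The total
variation of $\psi_j$ is at most $C2^{-j}$. Therefore
\[
\sum_j\|\psi_j*(f_j-\mathsf Ef_j)\|_1
\le C\sum_Q\sum_{2^j>|Q|}2^{-j}|Q|\,\|\one_Qf\|_1\le C\|f\|_1.
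\]
Next, $\mathsf Ef_j=\sum_{i<j}g_i$ with $g_i=\mathsf E(f\one_{\{\ell=i\}})$, and
$\|\sum_ig_i\|_2^2\le2\|f\|_1$. Lemma~\ref{lem:smooth} now gives
\begin{equation}\label{eq:Vpsi}
|\{V(\psi)>1\}|\le C\|f\|_1.
\end{equation}

\subsection{The rough part}

Put $A_0=2/\delta$, and write $f_j=f_j'+\sum_{s\ge1}b_j^s$, where
\[
f_j'=f_j\one_{\{j-m\le A_0\Lambda(f)\}},\qquad
b_j^s=f_j\one_{\{j-m=s>A_0\Lambda(f)\}}.
\]
A point $x$ contributes to $f_j'$ for at most $A_0\Lambda(f(x))$ values of $j$. By
\eqref{eq:size},
\begin{equation}\label{eq:L1part}
\sum_j\|\nu_j*f_j'\|_1\le C\sum_xf(x)\Lambda(f(x)).
\end{equation}
For the remaining terms we use the linearization.

\begin{lemma}\label{lem:products}
Let $s\ge1$ and let $\J$ be a window. Let $(b_j)$ be a finite family of finitely
supported functions, indexed by integers $j\in\J$ with $j>s$, such that
\[
0\le b_j\le D_{j-s},\qquad \E_jb_j\le2.
\]
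Put $B=\sum_j\|b_j\|_1$. There is a set $\Omega'$ with $|\Omega'|\le2^{-s}B$ and
\[
\Big\|\sup_J\Big|\sum_{j\le J}\nu_j*b_j\Big|\Big\|_{\ell_2(\Z\setminus\Omega')}^2
\le Cs^22^{-\delta s}B.
\]
\end{lemma}

Fix $s$. We first count the windows that contain some $j$ with $b_j^s\ne0$. If
$b_j^s(x)\ne0$, then at most $e^{s/A_0}$ of the $t_l$ are less than or equal to
$f(x)$. Also $\sigma_12^{(j-s-1)/2}\le D_{j-s-1}<f(x)$, so $2^j\le C2^sf(x)^2$.
Since $t_{l+1}\ge t_l^\kappa$, at most $Cs$ of the $t_l$ lie in
$(f(x),C2^sf(x)^2]$. Thus $|\{l:t_l\le2^j\}|\le e^{s/A_0}+Cs$, and at most
$Ce^{\delta s/2}$ windows occur.

Apply Lemma~\ref{lem:products} to $(b_j^s)_{j\in\J}$ for each $s$ and each of
these windows. For fixed $s$ the functions $b_j^s$ have disjoint supports, so
the masses $B$ add up to at most $\|f\|_1$. The union $\Omega''$ of all the
exceptional sets therefore satisfies $|\Omega''|\le\|f\|_1$. The Cauchy--Schwarz
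inequality over the windows gives
\begin{equation}\label{eq:L2part}
\Big\|\sum_s\sup_J\Big|\sum_{j\le J}\nu_j*b_j^s\Big|\Big\|_{\ell_2(\Z\setminus\Omega'')}
\le C\sum_s\big(e^{\delta s/2}s^22^{-\delta s}\|f\|_1\big)^{1/2}
\le C\|f\|_1^{1/2}.
\end{equation}
The series converges because $\log2>1/2$.

\subsection{Completion of Theorem~\ref{thm:random}}

Since $\Lambda\ge1$, the estimates \eqref{eq:L1part} and \eqref{eq:L2part} give
$|\{V(\nu^\pm)>1\}|\le C\sum_xf(x)\Lambda(f(x))$. Combining this with
\eqref{eq:V}, \eqref{eq:Vpsi} and $|\Omega|\le C\|f\|_1$ proves \eqref{eq:goal}.

\section{Proof of Lemma~\ref{lem:products}}\label{sec:products}

We begin with full sums. We claim that
\begin{equation}\label{eq:full}
\Big\|\sum_j\nu_j*c_j\Big\|_2^2\le C2^{-\delta s}\sum_j\|c_j\|_1
\qquad\text{whenever }|c_j|\le b_j.
\end{equation}
Expanding the square bounds the left side by
\[
\sum_j\|\nu_j\|_2^2\|c_j\|_2^2
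+2\sum_{j\le j'}\sum_y|c_{j'}(y)|\sum_xb_j(x)|\rho_{j,j'}(x-y)|.
\]
By \eqref{eq:size}, the $j$th term of the first sum is at most
$C(D_{j-s}/D_j)\|c_j\|_1\le C2^{-s/2}\|c_j\|_1$. Since $\E_jb_j\le2$, we have
\[
\sum_xb_j(x)|\rho_{j,j'}(x-y)|
\le2\sum_{I\in\Q_j}|I|\max_{x\in I}|\rho_{j,j'}(x-y)|\le2Z_{j,j'}.
\]
As $\J$ is a window, \eqref{eq:corr} bounds this by $C2^{-\delta j}$. Summing
over $j>s$ proves \eqref{eq:full}.

Split each $b_j$ into five parts. We may then assume that, for one fixed
$\gamma$, every $b_j$ is supported on the intervals $I\in\Q_j$ with
$5I\in\Q_j^\gamma$. Put $b_j=0$ for all other indices $j\ge0$. It suffices to
estimate the tails $\sum_{j\ge J}\nu_j*b_j$, $J\ge0$.

Let $\beta_j$ be the conditional expectation of $b_j$ with respect to
$\Q_j^\gamma$. Then $|\psi_j|*b_j\le5\beta_j$. Define
\[
\tau_j=\sum_{i\ge j}\beta_i,\qquad
h_j=\one_{\{\lfloor2^s\tau_j\rfloor>\lfloor2^s\tau_{j+1}\rfloor\}},\qquad
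n_j=\sum_{i>j}h_i,\qquad \Omega'=\{\tau_0>2^s\}.
\]
Since $\|\tau_0\|_1=B$, we have $|\Omega'|\le2^{-s}B$. Outside $\Omega'$ the
projections $h_i$ have bounded overlap:
$\sum_ih_i\le2^s\tau_0\le4^s$. For $|z|=1$, form the ordered products and the
full sum
\[
U_j(z)=\prod_{i>j}(1-h_i+zh_i)=z^{n_j},\qquad
\mathcal F(z)=\sum_jU_j(z)\,(\nu_j*b_j).
\]
The grids are nested, so $h_j$, $n_j$ and $U_j(z)$ are $\Q_j^\gamma$-measurable.
By \eqref{eq:through}, $\mathcal F(z)=\sum_j\nu_j*(U_j(z)b_j)$. Hence
\eqref{eq:full} gives
\begin{equation}\label{eq:Fz}
\sup_{|z|=1}\|\mathcal F(z)\|_2^2\le C2^{-\delta s}B.
\end{equation}

Fix $J$ and a point outside $\Omega'$, and let $v=\sum_{i\ge J}h_i\le4^s$ at that
point. If $n_j<v$, then $j\ge J$. Any other $j\ge J$ has $n_j=v$ and $h_j=0$.
With $w_{j,v}=\one_{\{n_j=v,\ h_j=0\}}$, it follows that
\begin{equation}\label{eq:twoterms}
\Big|\sum_{j\ge J}\nu_j*b_j\Big|
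\le\Big|\sum_{j:\,n_j<v}\nu_j*b_j\Big|+\sum_jw_{j,v}\,(|\nu_j|*b_j).
\end{equation}

The first sum is recovered from $\mathcal F$ by Cauchy's formula:
\[
\Big|\sum_{j:\,n_j<v}\nu_j*b_j\Big|
=\Big|\int_0^1\mathcal F(e(\theta))\sum_{0\le n<v}e(-n\theta)\dd\theta\Big|
\le\int_0^1|\mathcal F(e(\theta))|\min\{4^s,\|\theta\|^{-1}\}\dd\theta.
\]
The right side does not depend on $J$. By Minkowski's inequality and
\eqref{eq:Fz}, its squared $\ell_2$ norm is at most $Cs^22^{-\delta s}B$.

For the second sum, note that the indices $j$ with $w_{j,v}=1$ form an interval,
and that $\lfloor2^s\tau_j\rfloor=\lfloor2^s\tau_{j+1}\rfloor$ for each of them.
Thus $\sum_jw_{j,v}\beta_j\le\min\{2^{-s},\tau_0\}$. By \eqref{eq:split} and
\eqref{eq:through}, the second sum in \eqref{eq:twoterms} is at most
\[
\Big(\sum_{v'\ge0}\Big|\sum_j\nu_j*(w_{j,v'}b_j)\Big|^2\Big)^{1/2}
+10\,(2^{-s}\tau_0)^{1/2}.
\]
This again does not depend on $J$. Apply \eqref{eq:full} for each $v'$, and use
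$\sum_{v'}w_{j,v'}\le1$ and $\|\tau_0\|_1=B$. The squared $\ell_2$ norm is at
most $C2^{-\delta s}B$, which proves the lemma.\qed

\section{Proofs of Lemmas~\ref{lem:sumset} and~\ref{lem:blocks}}\label{sec:blocks}

\begin{proof}[Proof of Lemma~\ref{lem:sumset}]
Start with $X_0=\{0\}$, $U_0=\one_{\{0\}}$ and $f_0=0$. Define
\[
X_i=X_{i-1}+S_i,\qquad U_i=(u\one_{S_i})*U_{i-1},\qquad
f_i=(u\one_{S_i})*f_{i-1}+|S_i|\,U_{i-1}.
\]
By induction, $X_{i-1}$ and the supports of $U_{i-1}$ and $f_{i-1}$ lie in
$[-R_i,R_i]^d$. By (B2), the translates of this cube by the points of $S_i$ are
disjoint. Hence each point of $X_i$ is uniquely of the form $a_1+\dots+a_i$ with
$a_l\in S_l$. The function $U_i$ equals $u(a_1)\cdots u(a_i)$ at this point, and
vanishes outside $X_i$. Induction also gives
\begin{equation}\label{eq:fi}
\|f_i\|_1\le i|X_i|,\qquad \|f_i\|_\infty\le|S_1|+\dots+|S_i|.
\end{equation}

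Let $x\in X_{i-1}$ and $a\in S_i$. By (B2), the product of the finer factors
passes through the convolution:
\[
(K*U_{i-1})(x+a)=K(a)U_{i-1}(x)=|K(a)|\,U_i(x+a).
\]
For the other part of $f_i$ we have
\[
\big(K*(u\one_{S_i})*f_{i-1}\big)(x+a)=u(a)(K*f_{i-1})(x)+E_i(x+a),
\]
where
\[
E_i(x+a)=\sum_yf_{i-1}(y)\sum_{a'\in S_i\setminus\{a\}}u(a')K(a-a'+x-y).
\]
Since $R_i\ge i$, \eqref{eq:fi} gives $\|f_{i-1}\|_1\le(3R_i)^{d+1}$. By (B3), the
average of $|E_i|$ over $X_i$ is at most $1$. Multiply by $\overline{U_i}$ and
iterate. At $x=a_1+\dots+a_k$ we obtain
\[
\overline{U_k(x)}\,(K*f_k)(x)=\sum_{i=1}^k|S_i|\,|K(a_i)|
+\sum_{i=1}^k(\overline{U_i}E_i)(a_1+\dots+a_i).
\]

Choose $x$ uniformly in $X_k$, so that the $a_i$ are independent. By (B1), the
variable $Y_i=|S_i||K(a_i)|$ has mean at least $M$. Moreover
$Y_i'=MY_i/\E Y_i\le Y_i$ has mean $M$ and is bounded by $LM$, so its variance is
at most $LM^2$. By Chebyshev's inequality,
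\[
\PP\Big(\sum_iY_i<\frac{kM}2\Big)\le\frac{4L}k\le\frac14,\qquad
\PP\Big(\sum_i|E_i|>\frac{kM}4\Big)\le\frac4M\le\frac14.
\]
Thus $|K*f_k|\ge kM/4$ on at least half of $X_k$. By \eqref{eq:fi}, the function
$F=4f_k/(kM)$ satisfies \eqref{eq:F}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}(i)]
We show that there is $\varepsilon>0$ such that
\begin{gather}
|n|^\varepsilon\le|a_n|\le|n|^C\quad(|n|\ge C),\qquad
|a_n-a_m|\ge n^\varepsilon\quad(n\ge C,\ m\ne n),\label{eq:gaps}\\
|\{(n,m)\in[N,LN]^2:a_n-a_m=v\}|\le CL^CN^{1-\varepsilon}
\quad(v\ne0,\ N\ge C).\label{eq:reps}
\end{gather}
Granting this, let $S=\{a_n:N\le n\le LN\}$ with $N=\lceil R^{A'}\rceil$. By
\eqref{eq:gaps}, $K(a_n)=1/n$ on $S$, so (B1) holds. Condition (B2) holds once
$N^\varepsilon>2R$. The left side of (B3) is at most
\[
CL^CN^{-\varepsilon}\sum_{|y|\le2(LN)^C+2R}|K(y)|
\le CL^CN^{-\varepsilon}\log(LNR).
\]
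Since $L\le R$, a sufficiently large constant $A'$ gives (B2) and (B3).

Consider case (a). The growth bounds in \eqref{eq:gaps} are clear. For the
separation, use a component of odd degree when $m\notin[n/2,2n]$, and a
component $P_*$ of degree $D\ge2$ when $m\in[n/2,2n]$. Each gives
$|a_n-a_m|\ge cn$. In \eqref{eq:reps}, $P_*$ is strictly monotone on
$[N,\infty)$. So $h=n-m$ divides the nonzero integer $v_*=P_*(n)-P_*(m)$, which
is determined by $v$ and is $O((LN)^D)$. For each $h$ there are at most $D-1$
values of $m$. The divisor bound gives \eqref{eq:reps}.

In case (b), \eqref{eq:gaps} is clear. For \eqref{eq:reps}, we may assume that
$v>0$ and that a solution exists. Then $N^{c-1}/2\le v\le(LN)^c$. Put
$y(m)=(m^c+v)^{1/c}$. Every solution satisfies $|n-y(m)|\le N^{1-c}$. On $[N,LN]$,
\[
y''(m)=(c-1)v\,m^{c-2}(m^c+v)^{1/c-2}
\]
is comparable to $\eta=vN^{-c-1}$ up to factors $CL^C$, and
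$N^{-2}/2\le\eta\le L^cN^{-1}$. Let $h=\lfloor N^{\min(c-1,1)/2}\rfloor$. For
$N\ge C$, every solution has $\|y(m)\|\le1/(2h)$, so the number of solutions is
at most $C\sum_m\Phi_h(y(m))$. By van der Corput's second derivative test
\cite[Theorem~2.2]{GK},
\[
\Big|\sum_{N\le m\le LN}e(jy(m))\Big|
\le CL^C\big(N(j\eta)^{1/2}+(j\eta)^{-1/2}\big),\qquad j\ge1.
\]
Hence the number of solutions is at most $CL^C(N/h+(Nh)^{1/2}+Nh^{-1/2})$. This
proves \eqref{eq:reps}.
\end{proof}

In the other two cases we verify (B3) by Fourier analysis. Put
$K^J=K\one_{\{|n|\ge J\}}$.

\begin{lemma}\label{lem:majorant}
Let $K\in\ell_2(\Z)$ and $G\ge2J>4R$. Suppose that distinct points of a finite
set $S\subset\operatorname{supp}K$ are more than $G$ apart. If
$|\widehat{K^J}|\le W$ a.e.\ for a trigonometric polynomial $W$ of degree at most
$G$, then the left side of \textup{(B3)} is at most $\int_0^1W$.
\end{lemma}

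\begin{proof}
Let $g=u\one_S$. The inner sum in (B3) equals $(K^J*g)(a+r)$. Hence the sum over
$a$ equals $\langle K^J*g,g'\rangle$ for some $g'$ that is unimodular on $S+r$
and zero elsewhere. This is at most
$(\int W|\widehat g|^2)^{1/2}(\int W|\widehat{g'}|^2)^{1/2}$. By the separation,
both integrals equal $|S|\int W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}(ii)]
We use the major and minor arc estimates of Siegel--Walfisz and Vinogradov
\cite[Lemma~3.1 and Theorem~3.1]{Vaughan}. After partial summation they give the
following, for a fixed $B$ and all large $j$. If $|\theta-a/q|\le j^B2^{-j}$ with
$(a,q)=1$ and $q\le j^B$, then
\[
\widehat K_j(\theta)=\frac{\mu(q)}{\phi(q)}\widehat\psi_j(\theta-a/q)+O(j^{-2}),
\]
where $\mu$ and $\phi$ are the functions of M\"obius and Euler. For all other
$\theta$ we have $\widehat K_j(\theta)=O(j^{-2})$. Also
$|\widehat\psi_j(\theta)|\le C\min\{2^j\|\theta\|,(2^j\|\theta\|)^{-1}\}$, so
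$\sum_j|\widehat\psi_j|\le C$.

Fix $\theta$ and $s\ge0$. For large $j$, a fraction as above with
$2^s\le q<2^{s+1}$ lies within $4^{-s}/8$ of $\theta$. It is therefore the same
fraction for all such $j$. Since $\phi(q)\ge c\sqrt q$, these $j$ contribute at
most $C2^{-s/2}$ to the sum of the main terms. Thus, for $J=2^{j_0}$ large,
$|\widehat{K^J}|\le C$ almost everywhere. Moreover
$|\widehat{K^J}|\le C(j_0^{-1}+2^{-s_0/2})$ outside the
$j_0^B2^{-j_0}$-neighbourhood of the fractions with $q<2^{s_0}$. Choose first
$s_0$ and then $j_0$ large. We obtain $J>2R$ and a trigonometric polynomial
$W\ge|\widehat{K^J}|$ with $\int W\le(3R)^{-2}$.

Fix $G\ge\max\{2J,\deg W\}$. Let $S$ be the set of primes in $[N,LN]$ with no
other prime within distance $G$. By Brun's sieve \cite{HR}, only
$O_{G,L}(N/\log^2N)$ primes are discarded. By the prime number theorem,
$\sum_SK\to\log L$ as $N\to\infty$. For large $N$, conditions (B1) and (B2) hold,
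and Lemma~\ref{lem:majorant} gives (B3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}(iii)]
Write $t=t_{l-1}$, $N=t_l$ and $G=t^{1/2}$. Then $\sigma_n\le2/t$ for $n\ge N/2$.
Call $n$ \emph{crowded} if $\xi_{n'}=1$ for some $n'$ with $0<|n-n'|\le G$. For
large $l$, independence gives
\[
\E\sum_{\substack{N\le n\le tN\\ n\text{ crowded}}}K(n)
\le\sum_{N\le n\le tN}\frac{4G}{tn}\le Ct^{-1/2}\log t.
\]
This is summable in $l$. So almost surely the sum over crowded $n$ is at most
$1$ for all large $l$. By \eqref{eq:fourier} at $\theta=0$, for large $l$ we also
have $\sum_{N\le n\le LN}K(n)\ge\log L-1$, whatever $L$ is.

Let $S$ be the set of uncrowded $n\in[N,LN]$ with $\xi_n=1$. As $L\le t$, it lies
in $[1,t_l^2]$ and $\sum_SK\ge M$. Since
$N\sigma_N\le n\sigma_n\le LN\sigma_N$ on $S$, (B1) holds. Put $J=G/2$. If $2R<J$,
then (B2) holds. By \eqref{eq:fourier} and summation by parts,
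\[
|\widehat{K^J}(\theta)|\le CJ^{-(1-\alpha)/4}+C\min\{1,(J\|\theta\|)^{-1}\}
\le CJ^{-(1-\alpha)/4}+C\Phi_h(\theta),\qquad h=\lfloor J^{1/2}\rfloor.
\]
Lemma~\ref{lem:majorant} bounds the left side of (B3) by $CJ^{-(1-\alpha)/4}$.
So $S$ is a block when $R\le t^{1/A}$ and $l\ge l_0$, with $A$ and $l_0$ large.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:random} and~\ref{lem:smooth}}\label{sec:aux}

We use Bernstein's inequality. If $Y$ is a sum of independent centred real
variables bounded by $b$, with total variance at most $v$, then
$\PP(|Y|>t)\le2\exp(-t^2/(2v+2bt/3))$.

\begin{proof}[Proof of Lemma~\ref{lem:random}]
By symmetry, take $\nu=\nu^+$. The variables $\nu_j(n)$ are independent and
centred, and
\[
|\nu_j(n)|\le1/D_j,\qquad \E\,\nu_j(n)^2\le1/(2^jD_j).
\]
Let $\mathcal A_j$ be the event that $\xi_n=1$ for at most $2D_j$ values of
$n\in[2^j,2^{j+1})$. By Chebyshev's inequality, $\PP(\mathcal A_j^c)\le1/D_j$,
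which is summable. On $\mathcal A_j$ we have $\|\nu_j\|_1\le3$ and
$\|\nu_j\|_2^2\le3/D_j$. The Borel--Cantelli lemma gives \eqref{eq:size}.

For fixed $I$ and $\theta$, Bernstein's inequality gives
$\PP(|\widehat{\nu_j\one_I}(\theta)|>D_j^{-1/4})\le C\exp(-cD_j^{1/2})$. Take the
union over the at most $4^j$ relevant intervals and over $\theta\in4^{-j}\Z/\Z$.
The derivative in $\theta$ is at most $C4^j/D_j$, so \eqref{eq:fourier} follows.

We turn to \eqref{eq:corr}. For a pair $(j,j')$ as in the statement, put
\[
\Theta=D_j\sigma_{2^{j'}}\ge\sigma_1^22^{8\delta j}.
\]
If $j<j'$, condition on a value of $\nu_j$ in $\mathcal A_j$. Then
$\rho_{j,j'}(u)$ is a sum of independent centred terms bounded by
$2^{-j'}/\Theta$, with total variance at most $3\cdot4^{-j'}/\Theta$. If $j=j'$
and $u\ne0$, split the sum according to the parity of $\lfloor n/|u|\rfloor$.
Each half then has the same properties, without conditioning. In both cases
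\[
\PP\big(|\rho_{j,j'}(u)|>2^{-j'}\Theta^{-1/4}\big)\le C\exp(-c\Theta^{1/2}),
\qquad |\rho_{j,j'}(u)|\le2^{j-j'}/\Theta.
\]
Thus each summand of $Z_{j,j'}$ has (conditional) mean at most
$C2^{-j'}2^{-2\delta j}$. There are at most $C2^{j'}$ nonzero summands, so the
(conditional) mean of $Z_{j,j'}$ is at most $C2^{-2\delta j}$.

Let $\mathcal B_{j,j'}=\mathcal A_j\cap\{Z_{j,j'}>2^{-\delta j}\}$. For
$j'\le10j$, Markov's inequality gives $\PP(\mathcal B_{j,j'})\le C2^{-\delta j}$.
For $j'>10j$, condition on $\nu_j$ as before. Each summand of $Z_{j,j'}$ is at
most $3/D_{j'}\le C2^{j/2-j'}$. Two summands whose indices differ by more than
$2^{j+3}$ are conditionally independent. The conditional variance of $Z_{j,j'}$
is therefore at most $C2^{2j-j'}$. For large $j$, Chebyshev's inequality gives
$\PP(\mathcal B_{j,j'})\le C2^{3j-j'}$.

Hence $\sum_j\PP(\bigcup_{j'}\mathcal B_{j,j'})<\infty$, and almost surely
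\eqref{eq:corr} holds for all large $j$. For the finitely many other $j$, use
$Z_{j,j'}\le2^{j+2}\|\nu_j\|_1\|\nu_{j'}\|_1$ and \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $\Psi_j$ be convolution with $\psi_j$. This kernel has mean zero, support in
$\{|n|<2^{j+1}\}$, bounded $\ell_1$ norm and total variation at most $C2^{-j}$.
Summation by parts gives $\|\psi_j*h\|_1\le C2^{-|i-j|}\|h\|_1$ for each Haar
function $h$ in the range of $\Delta_i$. So $\Psi_j\Delta_i$ has norm at most
$C2^{-|i-j|}$ on $\ell_1$ and at most $C$ on $\ell_\infty$. By interpolation and
$\Psi_j^*=-\Psi_j$,
\[
\|\Delta_{j+l'}\Psi_j\Delta_{j+l}\|_{2\to2}\le C2^{-(|l|+|l'|)/4},
\qquad l,l'\in\Z.
\]
Put $G_j=\sum_{i<j}g_i$, and write
$\Psi_jG_j=\sum_{l,l'}\Delta_{j+l'}\Psi_j\Delta_{j+l}G_j$. For fixed $l,l'$, the
terms are martingale differences in $j$. Doob's inequality bounds the $\ell_2$
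norm of their maximal partial sum by
$C2^{-(|l|+|l'|)/4}(\sum_{j\ge0}\|\Delta_{j+l}G_j\|_2^2)^{1/2}$. By orthogonality
and the dual form of Doob's inequality,
\[
\sum_{j\ge0}\|\Delta_{j+l}G_j\|_2^2=\Big\|\sum_i\E_{i+l+1}g_i\Big\|_2^2
\le4\Big\|\sum_ig_i\Big\|_2^2.
\]
Summing over $l$ and $l'$ proves the lemma.
\end{proof}

\appendix
\section{Ergodic series}\label{sec:ergodic}

We prove Corollary~\ref{cor:ergodic}. Let $\mu$ denote the invariant probability
measure.

\subsection{Divergence}

We follow the method of Stein \cite{Stein}. We first show that, for every
$\eta\in(0,1/2)$, there is $g\in L_1$ with
\begin{equation}\label{eq:g}
\|g\|_1\le5\eta^{1/2},\qquad \mu\{H^*g\le\eta^{-1/2}\}\le5\eta.
\end{equation}
Put $A=\log(1/\eta)$ and take $M\ge16$ with $8A/M\le\eta^2$. By
Section~\ref{sec:main}, there are a finitely supported $F$ and a finite nonempty
set $E\subset\Z^d$ with $|HF|\ge1$ on $E$ and $|E|\ge M\|F\|_1/8$. Fix $N$ such
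that $H_NF=HF$ on $E$.

Let $\zeta_y$, $y\in\Z^d$, be independent variables. Each is a standard real
Gaussian with probability $\min\{1,A/|E|\}$, and is zero otherwise. Put
$G=\zeta*F$. Then $\E|G(x)|\le\eta^2$. With probability at least $1-\eta$, one of
the $\zeta_y$ with $y\in x-E$ is Gaussian. Its coefficient in
$H_NG(x)=\sum_y\zeta_yH_NF(x-y)$ has modulus at least $1$. Conditioning on the
other variables gives $\PP(|H_NG(x)|\le\eta)\le2\eta$.

Take a cube $Q$ so large that all but a fraction $\eta$ of its points $x$ satisfy
$x-a_n\in Q$ for $0<|n|\le N$. By the Rokhlin lemma for free actions \cite{KW},
there is a set $B$ whose images $T^yB$, $y\in Q$, are disjoint and cover measure
at least $1-\eta$. Define $g_0=G(y)$ on $T^yB$, and $g_0=0$ elsewhere. Then
\[
\E\big[\eta^{-1}\|g_0\|_1+\mu\{|H_Ng_0|\le\eta\}\big]\le5\eta.
\]
For a suitable realization, $g=\eta^{-3/2}g_0$ satisfies \eqref{eq:g}.

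Now let $\mathcal C_n=\{f\in L_1:\mu\{H^*f\le n\}\ge1/n\}$. Passing to almost
everywhere convergent subsequences shows that $\mathcal C_n$ is closed. Suppose
that it has an interior point $f$. For small $\eta$, the functions $f+ig$,
$1\le i\le2n$, all belong to $\mathcal C_n$. Two of the $2n$ corresponding sets
intersect in measure at least $1/(2n^2)$, and $H^*g\le2n$ on that intersection.
This contradicts \eqref{eq:g} for small $\eta$. By Baire's theorem some $f$ lies
in no $\mathcal C_n$, and then $H^*f=\infty$ a.e. This proves (i).

\subsection{Convergence}

Calder\'on's transference principle \cite{Cal} carries
Theorem~\ref{thm:random}(i) over to every action, with the sum replaced by an
integral. If $\int|f|\Lambda(|f|)<\infty$, it follows that
$H^*(f\one_{\{|f|>t\}})\to0$ in measure as $t\to\infty$. So it suffices to prove
(ii) for bounded $f$.

The series with kernel $\psi$ converges by Cotlar's theorem. For $\nu$ and large
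$j$, divide the range $2^j\le|n|<2^{j+1}$ into $2j^2$ intervals $I$ of nearly
equal length. By \eqref{eq:fourier} and the spectral theorem,
\[
\sum_j\sum_I\Big\|\sum_{n\in I}\nu(n)f\circ T^{-n}\Big\|_2<\infty.
\]
So the partial sums converge a.e.\ along the endpoints of these intervals. By
\eqref{eq:split} and \eqref{eq:fourier}, we have
$\sum_{n\in I}|\nu(n)|\le C(D_j^{-1/4}+j^{-2})$, which tends to zero. This
controls the intermediate partial sums and proves (ii).

For (iii), take $\sigma_n=1/2$ and $\xi_n=(1+\epsilon_n)/2$, with independent
signs for all $n\ne0$. Then $\Lambda$ is bounded and $K(n)=(1+\epsilon_n)/n$.
Reversing the signs $\epsilon_n$ with $n>0$ gives a kernel $K'$ with the same
law, and $K-K'=2\epsilon_nn^{-1}\one_{\{n>0\}}$. Apply (ii) to $K$ and $K'$, with
$T^{-1}$ in place of $T$.

\end{document}
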